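\documentclass[11pt]{article}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{enumitem}
\setlist[enumerate]{label=(\roman*),topsep=2pt,itemsep=0pt}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newcommand{\sub}{\subseteq}
\newcommand{\sm}{\setminus}
\newcommand{\eps}{\varepsilon}
\newcommand{\routine}[1]{\begin{center}#1\end{center}\vspace{-0.2cm}}
\DeclareMathOperator{\tail}{tail}

\title{Tight Hamilton decompositions and the wreath conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that for fixed $k$ and large $n$ the complete $k$-uniform hypergraph on $n$ vertices can be decomposed into tight Hamilton cycles whenever $n$ divides $\binom nk$, as conjectured by Bailey and Stevens. The underlying theorem, on quasirandom directed hypergraphs, also gives the wreath conjecture of Baranyai and Katona for fixed $k$ and large $n$, and solves Dudeney's round table problem for large $n$.
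\end{abstract}

\section{Introduction}

A \emph{tight Hamilton cycle} in a $k$-uniform hypergraph (or $k$-graph) consists of all sets of $k$ consecutive vertices in some cyclic ordering of the vertex set. Our subject is a conjecture made by Bailey and Stevens~\cite{BS} in 2010.

\medskip\noindent{\bf Bailey--Stevens Conjecture.}
If $2\le k\le n-2$ and $n$ divides $\binom nk$, then the complete $k$-graph $K^k_n$ has a decomposition into tight Hamilton cycles.
\medskip

We establish this when $n$ is large in terms of $k$, in a form that allows any overlap between consecutive edges. If $1\le d\le k$ and $d\mid n$, then keeping every $d$th edge of a tight Hamilton cycle gives a \emph{Hamilton $(k-d)$-cycle}, which has $n/d$ edges.

\begin{theo}\label{complete}
For every $k\ge2$ there is $n_0$ such that if $n\ge n_0$, $1\le d\le k$, $d\mid n$ and $\frac nd\mid\binom nk$, then $K^k_n$ has a decomposition into Hamilton $(k-d)$-cycles.
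\end{theo}

The case $d=1$ is the conjecture above. For $d=\gcd(n,k)$ the cycles are known as \emph{wreaths}, and the divisibility conditions always hold, as $n\mid k\binom nk$. Thus we also obtain, for fixed $k$ and large $n$, the \emph{wreath conjecture} of Baranyai~\cite{Ba2} and Katona~\cite{Ka}, that $K_n^k$ can always be decomposed into wreaths.

Our second result concerns Dudeney's round table problem~\cite{Du}. This asks for $\binom{n-1}2$ seatings of $n$ people at a round table in which each person sits between each pair of the others exactly once.

\begin{theo}\label{dudeney}
For all large $n$ there is a set of Hamilton cycles of $K_n$ such that every path with two edges lies in exactly one of them.
\end{theo}

Both results come from one theorem on directed hypergraphs. Let $V$ be a set of $n$ vertices. An \emph{arc} is a $k$-tuple of distinct vertices, and a \emph{state} is a $(k-1)$-tuple of distinct vertices. The arc $(x_1,\dots,x_k)$ has \emph{tail} $(x_1,\dots,x_{k-1})$ and \emph{head} $(x_2,\dots,x_k)$. A \emph{$k$-digraph} $G$ is a set of arcs. It is \emph{balanced} if each state is the head and the tail of equally many arcs of $G$. In that case the number of arcs with a given vertex $x$ in position $i$ does not depend on $i$. We call this number the \emph{degree} of $x$, and call $G$ \emph{regular} if all degrees are equal. A \emph{Hamilton cycle} is the set of $k$-tuples of consecutive vertices in a cyclic ordering of $V$.

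A \emph{pattern} $\pi$ is an arc with one entry replaced by a blank $*$, and its \emph{support} is the set of the other $k-1$ entries. Let $G(\pi)$ be the set of vertices that complete $\pi$ to an arc of $G$. We say $G$ is \emph{$(\xi,s)$-typical with density $\rho$} if $|\bigcap_{\pi\in\Pi}G(\pi)|=(\rho^{|\Pi|}\pm\xi)n$ for every set $\Pi$ of at most $s$ patterns with distinct supports.

\begin{theo}\label{main}
For every $k\ge2$ there is $s$ such that for all $\rho>0$ there are $\xi>0$ and $n_0$ with the following property. Every balanced regular $k$-digraph on $n\ge n_0$ vertices that contains a $(\xi,s)$-typical $k$-digraph with density $\rho$ has a decomposition into Hamilton cycles.
\end{theo}

For graphs, these questions begin with Walecki's decomposition of $K_{2n+1}$ into Hamilton cycles, and the case $k=2$ of Theorem~\ref{main} follows from the work of K\"uhn and Osthus~\cite{KO1} on robust expanders. For hypergraphs, the case $d=k$ of Theorem~\ref{complete} is Baranyai's theorem~\cite{Ba1} on perfect matchings. K\"uhn and Osthus~\cite{KO2} obtained decompositions into Hamilton cycles in the much weaker sense of Berge. Tight Hamilton decompositions have been constructed for various small parameters, for example in~\cite{BS,MR}. We refer to~\cite{GKO} for a survey.

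The closest general results that we know are approximate. Frieze, Krivelevich and Loh~\cite{FKL} (for $k=3$) and Bal and Frieze~\cite{BF} covered almost all edges of suitable quasirandom $k$-graphs by edge-disjoint tight Hamilton cycles. Joos, K\"uhn and Sch\"ulke~\cite{JKS} did so for almost regular $k$-graphs of minimum codegree at least $(1/2+o(1))n$. In another direction, Glock, Joos, K\"uhn and Osthus~\cite{GJKO} proved that quasirandom $k$-graphs with degrees divisible by $k$ have tight Euler tours, a result that we use. Dudeney's problem was solved for even $n$ by Kobayashi, Kiyasu-Zen'iti and Nakamura~\cite{KKN}, while for odd $n$ the earlier solutions that we know cover only special families.

Our framework comes from the proof of Ringel's conjecture by Keevash and Staden~\cite{KS}. They orient the host graph in advance, split it randomly into parts reserved for different tasks, and grow all the copies at once by matchings in auxiliary hypergraphs, in which copy--vertex incidences are resources on the same footing as arcs. Their exact step for paths uses a reduction to designs that is particular to graphs. We replace it by a new construction, which first distributes the leftover arcs among a few of the cycles and then repairs the incidences one vertex at a time. The idea of handling all possible leftovers by one sparse family of local pieces is that of the refined absorption of Delcourt and Postle~\cite{DP}. We also use Montgomery's robust templates~\cite{Mo}, the random routing of Valiant and Brebner~\cite{VB}, the absorbing paths of R\"odl, Ruci\'nski and Szemer\'edi~\cite{RRS}, and random walks in the manner of~\cite{JKS}.

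\subsection{Notation}

A \emph{window} of a linear or cyclic sequence is a $k$-tuple of consecutive terms. A \emph{walk} in $G$ is a sequence whose windows are arcs of $G$. It is \emph{closed} if the sequence is cyclic, and is a \emph{path} if the sequence is linear with no repeated vertex. Its first and last $k-1$ terms are the states at which it \emph{starts} and \emph{ends}. The \emph{last vertex} of $(x_1,\dots,x_k)$ is $x_k$.

We let $\Delta(G)=\max_\pi|G(\pi)|$. For $j<k$, at most $\Delta(G)n^{k-1-j}$ arcs of $G$ have $j$ given vertices in $j$ given positions.

An event holds \emph{whp} if it fails with probability at most $\exp(-n^{\Omega(1)})$, so polynomially many such events whp hold together. The notation $a\ll b$ means that $a$ is sufficiently small in terms of $b$. We ignore rounding where it does not matter.

\section{Proof overview and algorithm}\label{sec:alg}

Let $G$ be as in Theorem~\ref{main}, with degree $N$. We think of the $N$ cycles as \emph{rows}, each to be filled with a cyclic sequence of vertices. There are two requirements: every arc is used once, and every row contains every vertex once.

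We reserve a sparse random set $X$ of arcs and a small set $W_0$ of rows. The other rows are made into Hamilton cycles that use all arcs outside $X$, apart from a set $A$ belonging to $W_0$. What remains of $X$ is a balanced regular $k$-digraph $L$ that we cannot predict, and the rows of $W_0$ must decompose $A\cup L$. They are prepared for this in three stages.

The subroutine WIRES makes the problem local. Regarding $L$ as a circulation on the set of states, we construct a set $B$ of arcs and many sets $H_\nu$ of bounded size, such that $B\cup L$ can always be partitioned into balanced sets $H'_\nu\sub H_\nu$.

The subroutine JUNCTIONS allows the rows to take up any balanced subset of $H_\nu$. For each $e\in H_\nu$, one row visits the tail of $e$ and then follows an `exit' to a common state $\mu_\nu$. If the rows for $e\in H'_\nu$ first traverse their arcs, then by balance the same exits can still be shared out among the rows. This meets the first requirement, but changes which vertices occur in which rows.

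The subroutine TOKENS restores the second requirement. Two rows that pass through the same two states can exchange the paths between them without affecting the set of arcs used. If these paths have the same vertex set except that one also contains $x$, then the exchange moves $x$ and no other vertex. We can therefore treat each vertex separately, by a bipartite matching.

\subsection{Formal statement of the algorithm}

We take $s$ large in terms of $k$, and fix parameters
\[ n^{-1}\ll\xi\ll h^{-1}\ll\eta\ll u\ll p\ll\gamma\ll\rho,s^{-1}. \]
Let $m=\lfloor(2p-2u)n^{k-1}\rfloor$, and let $W_0$ be a set of $N_0=\lceil\gamma n^{k-1}\rceil$ rows. Throughout Section~\ref{sec:alg}, implicit constants depend only on $k$ and $\rho$. We need three definitions.

A \emph{gadget} is a family of sequences whose terms are \emph{constants} (vertices) or \emph{variables}, such that no window repeats a term, and the windows have non-empty and pairwise distinct sets of variables. To \emph{embed} some gadgets in a $k$-digraph $R$ is to give values to their variables so that all windows become distinct arcs of $R$. Within a gadget, the values must differ from each other and from its constants.

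Suppose that some rows $w$ each have a set $U_w\sub V$ and some \emph{segments}, which are sequences of distinct vertices, disjoint from each other and from $U_w$. To \emph{complete} these rows in $R$ is to arrange the segments and the vertices of $U_w$ cyclically for each $w$, so that the windows not lying within a segment are arcs of $R$, and are distinct over all these rows.

A \emph{route} is any sequence of states, and its \emph{steps} are its pairs $(t,t')$ of consecutive terms. Its \emph{chain} is the formal sum of the symbols $[t,t']$ over its steps, where $[t',t]=-[t,t']$ and $[t,t]=0$. A \emph{routing system} for $X$ consists of a route $Q_e$ from the head of $e$ to its tail for each $e\in X$, together with some closed routes (repetition is allowed). We require that for every balanced $L\sub X$ one can select some of the routes, including $Q_e$ exactly when $e\in L$, so that their chains sum to zero.

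\routine{SPLIT}
\begin{enumerate}
\item Independently put each arc of the given typical subdigraph in at most one of $G_1,\dots,G_5$, $X_1,X_2$, with probability $1/6$ for each $G_i$ and $p/\rho$ for each $X_i$. Let $X=X_1\cup X_2$.
\end{enumerate}

\routine{WIRES}
\begin{enumerate}
\item Take the routing system for $X$ given by Lemma~\ref{route}. Form a multigraph, the \emph{network}, with a node for each route and a node for each step $(t,t')$ with $t\ne t'$ of each route. Join each step to its route by an edge labelled $\{t,t'\}$. For each pair $\{t,t'\}$, place the multigraph of Lemma~\ref{flow}(ii) on the steps between $t$ and $t'$, and label its edges $\{t,t'\}$.
\item For each edge of the network, with label $\{t,t'\}$ say, embed in $G_1$ two gadgets $(t,z,t')$ and $(t',z',t)$, where $z,z'$ each consist of $k$ variables. The resulting walks are the \emph{wires} of this edge. Let $B$ be the set of all arcs of wires.
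\item For each node $\nu$, let $H_\nu$ consist of the arcs of the wires of all edges at $\nu$, together with $e$ if $\nu$ is the route $Q_e$.
\end{enumerate}

\routine{JUNCTIONS}
\begin{enumerate}
\item For each node $\nu$, embed in $G_2$ the gadget with sequences $(\tail(e),z_e,\mu_\nu)$ for $e\in H_\nu$, where each $z_e$ consists of $k$ variables and $\mu_\nu$ of $k-1$ variables. Avoid all vertices of arcs in $H_\nu$. The resulting paths are the \emph{exits} of $\nu$, and the $z_e$ are their \emph{interiors}.
\item For each $\nu$ and $e\in H_\nu$ create a \emph{cell} $(\nu,e)$, to be filled later by a path starting at $\tail(e)$ and ending at $\mu_\nu$. The vertices of these two states are \emph{fixed} in the cell. The last vertex of $e$ and the interior vertices of all exits of $\nu$ are \emph{optional} in the cell.
\item Put each cell in a row of $W_0$, which then \emph{claims} its fixed and optional vertices. Do this so that no row claims a vertex twice and each row has $O(pn/\gamma)$ cells.
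\end{enumerate}

\routine{TOKENS}
\begin{enumerate}
\item For $x\in V$, let $F_x$ be the set of rows having a cell in which $x$ is optional. Let
\[ b_x=m+|\{\text{arcs of $B$ with last vertex $x$}\}|+|\{\text{exits with $x$ in the interior}\}| \]
and $a_x=|F_x|-b_x$. Apply Lemma~\ref{template} with $F=F_x$ and $a=a_x$ to get a bipartite graph between a set $T_x$ of \emph{tokens} and $F_x\cup F'_x$. Choose each $F'_x$ among the rows of $W_0$ not claiming $x$, so that each row is in $O(pn/\gamma)$ of these sets. The rows in $F'_x$ now claim $x$.
\item Fix a prime $q_0\in(100k,200k)$. Process the tokens in turn. If a token in $T_x$ has neighbours $w_1,\dots,w_j$, take variables $y_a$ for $a\in\mathbb Z_{q_0}\sm\{0\}$ and two sequences $t,t'$ of $k-1$ variables. Form the $j$ sequences
\[ (t,y_i,y_{2i},\dots,y_{(q_0-1)i},t'),\qquad 1\le i\le j, \]
and insert the constant $x$ in the middle of the first. Embed this gadget in $G_3$, avoiding all vertices claimed so far by $w_1,\dots,w_j$. Give each $w_i$ a cell, to be filled later by one of these $j$ paths. The values of all the variables are fixed in this cell and claimed by $w_i$.
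\end{enumerate}

\routine{FILL}
\begin{enumerate}
\item For $w\in W_0$, let $U_w$ be the set of vertices not claimed by $w$. Represent each cell of $w$ by the segment consisting of its starting state followed by its ending state. Complete these rows in $G_4$.
\item Let $A$ be the set of all arcs used so far in $G_1\cup\dots\cup G_4$.
\end{enumerate}

\routine{APPROXIMATE DECOMPOSITION}
\begin{enumerate}
\item Let $G'=G\sm(A\cup X)$, and let $W_1$ be a set of $N_1=\lfloor|G'|/((1-u)n)\rfloor$ new rows. Choose sets $U_w$ and families $\mathcal P_w$ of paths in $G'$, for $w\in W_1$, by Lemma~\ref{bulk}.
\item Let the segments of $w$ be the paths in $\mathcal P_w$ and the single vertices lying neither on these paths nor in $U_w$. Complete these rows in $X_1$.
\end{enumerate}

\routine{COVER}
\begin{enumerate}
\item Let $W_2$ be a set of $N_2=N-N_0-N_1$ new rows. Distribute the unused arcs of $G'$ among them as segments, at most $\sqrt\eta n$ to a row.
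\item For $w\in W_2$, let $U_w$ be the set of vertices in no segment of $w$. Complete these rows in $X_2$.
\end{enumerate}

\routine{REROUTE}
\begin{enumerate}
\item Let $L$ be the set of unused arcs of $X$. Fill the cells by Lemma~\ref{absorb}, so that the rows of $W_0$ become Hamilton cycles decomposing $A\cup L$.
\end{enumerate}

\medskip
By McDiarmid's inequality, after SPLIT whp each $G_i$ is $(2\xi,s)$-typical with density $\rho/6$, and each $X_i$ is $(2\xi,s)$-typical with density $p$. We fix such an outcome. In particular $|X(\pi)|=(2p\pm4\xi)n$ for every pattern $\pi$, and
\begin{equation}\label{Xdeg}
\text{each vertex occupies each position in $(2p\pm5\xi)n^{k-1}$ arcs of $X$.}
\end{equation}

\subsection{Preliminaries}

Besides the inequalities of Chernoff and McDiarmid, we use the following bound. It follows from Markov's inequality, as $\mathbb E\,2^{\sum Y_i/b}\le e^{\mu/b}$.

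\begin{lemma}\label{dom}
Let $Y_1,Y_2,\dots$ be finitely many random variables with values in $[0,b]$, revealed in order. If the sum of their expectations conditional on the past is always at most $\mu$, then $\mathbb P(\sum Y_i>2\mu)\le e^{-\mu/3b}$.
\end{lemma}

In a hypergraph with edge weights $\omega\ge0$, the \emph{weighted degree} of a vertex and the \emph{weighted codegree} of a pair are the total weights of the edges containing them.

\begin{lemma}\label{nibble}
Fix $r$ and let $n\to\infty$. Let $\mathcal H$ be a weighted hypergraph with at most $n^r$ edges, each non-empty and of size at most $r$, with weighted degrees at most $1$ and weighted codegrees at most $n^{-1/2}$. Suppose we have at most $n^r$ functions $f:\mathcal H\to[0,r]$, each with $\sum_e\omega(e)f(e)\ge n^{2/3}$. Then some matching $\mathcal M$ has $\sum_{e\in\mathcal M}f(e)=(1+o(1))\sum_e\omega(e)f(e)$ for all these $f$.
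\end{lemma}

\begin{proof}
Ehard, Glock and Joos~\cite[Theorem 1.2]{EGJ} proved the following, for $\delta\in(0,1)$, $\eps=\delta/(50(r+1)^2)$ and large $D$. Suppose an $(r+1)$-graph has degrees at most $D$, codegrees at most $D^{1-\delta}$ and at most $\exp(D^{\eps^2})$ edges. Given at most $\exp(D^{\eps^2})$ non-negative functions $f$ on its edges with $\sum f\ge D^{1+\delta}\max f$, there is a matching on which each $f$ sums to $(1\pm D^{-\eps})D^{-1}\sum f$.

We apply this with $D=n^{r+1}$ and $\delta=1/(2r+2)$, after replacing each edge $e$ by $\lfloor D\omega(e)\rfloor$ copies and padding each copy to size $r+1$ with new vertices. The rounding changes $\sum\omega f$ by at most $r/n$.
\end{proof}

Next we record two facts on flows, which we regard as antisymmetric functions on the oriented edges of a multigraph.

\begin{lemma}\label{flow}
\begin{enumerate}
\item For $q,b\in\mathbb N$, an integer circulation bounded in absolute value by $qb$ is a sum of $q$ integer circulations bounded in absolute value by $b$.
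\item On any finite set there is a multigraph, of maximum degree at most an absolute constant, in which every function from the vertices to $\{0,\pm1\}$ with sum zero is the net outflow of a flow with values in $\{0,\pm1\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), call the circulation $f$. By the integrality theorem for flows, the values of $f/q$ can be rounded up or down to give an integer circulation $f_1$. Then $|f_1|\le b$ and $|f-f_1|\le(q-1)b$, and we use induction. For (ii), take a bounded degree expander (see~\cite{HLW}) and repeat its edges a bounded number of times, so that every cut has at least as many edges as its smaller side has vertices. Then apply the max-flow min-cut theorem.
\end{proof}

\begin{lemma}\label{template}
Let $\tau$ be a large integer, and let $F$ be a set and $a$ an integer with $0\le a\le|F|\le\tau$. There is a bipartite graph of maximum degree at most $40$ between a set $T$ of size $3\tau$ and $F\cup F'$, where $F'$ is disjoint from $F$ and $|F'|=3\tau-a$, such that $T$ has a perfect matching to $F^*\cup F'$ for every $F^*\sub F$ of size $a$.
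\end{lemma}

\begin{proof}
Montgomery~\cite{Mo} showed that there is a bipartite graph of maximum degree at most $40$ between $T$ and $Y\cup Z$, with $|Y|=|Z|=2\tau$, such that $T$ has a perfect matching to $Y\cup Z'$ for every $Z'\sub Z$ of size $\tau$. Identify $F$ with a subset of $Z$. Let $F'$ consist of $Y$ and $\tau-a$ further vertices of $Z$, and delete the rest of $Z$.
\end{proof}

The last two lemmas of this subsection carry out all embeddings and completions. Call a family of gadgets \emph{$\eps$-bounded} if each has at most $s$ variables and at most $s$ windows, and each $S\sub V$ with $|S|<k$ is the set of constants of at most $\eps n^{k-|S|}$ windows in total.

\begin{lemma}\label{embed}
Let $n^{-1}\ll\xi,\eps\ll\rho,s^{-1},k^{-1}$, and let $R$ be $(\xi,s)$-typical with density $\rho$. Any $\eps$-bounded family of gadgets can be embedded in $R$, one gadget at a time, so that the set $Z$ of arcs used has $\Delta(Z)\le C\eps n$, where $C=2(4/\rho^s)^k$. Moreover, each gadget can be required to avoid a set of at most $\rho^sn/10$ vertices, which may depend on the earlier embeddings.
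\end{lemma}

\begin{proof}
We give each variable in turn a uniformly random permitted value, such that every window that it completes becomes an unused arc of $R$. We stop if $\Delta(Z)>C\eps n$. The windows completed by one variable define at most $s$ patterns. Their supports are distinct, since the windows have distinct sets of variables. So until we stop there are at least $\rho^sn/2$ choices at each step.

Given any history before its gadget, a window with set of constants $S$ becomes a given arc $e$ with probability at most $(2/(\rho^sn))^{k-|S|}$, and only if $S$ is contained in $e$. The sum of these bounds over all windows is at most $2^k(2/\rho^s)^k\eps=C\eps/2$. Each gadget adds at most $s$ to $|Z(\pi)|$ for any pattern $\pi$, so by Lemma~\ref{dom} whp we never stop.
\end{proof}

\begin{lemma}\label{close}
Let $n^{-1}\ll\xi,\eta\ll u\ll\sigma,k^{-1}$, and let $R$ be $(\xi,2)$-typical with density $\rho'\ge\sigma$. Consider at most $n^k$ rows $w$, each with $n_w:=|U_w|\ge un/2$ and at most $\eta n$ segments. Suppose that
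\begin{enumerate}[label=(\alph*)]
\item $|U_w\cap\bigcap_{\pi\in\Pi}R(\pi)|\ge\sigma n_w$ for each $w$ and each set $\Pi$ of at most $k$ patterns with distinct supports;
\item for $1\le j<k$, each $j$-tuple is an initial or final part of at most $\eta n^{k-j}$ segments in total;
\item $\sum_{w:\,S\sub U_w}n_w^{1-k}\le4^ku$ for each $k$-set $S$.
\end{enumerate}
Then the rows can be completed in $R$.
\end{lemma}

\begin{proof}
Take $u\ll\delta\ll\alpha\ll\sigma,k^{-1}$. By a random choice, fix sets $U^0_w\sub U_w$ of size at most $2\delta n_w$ that contain at least $\sigma\delta n_w/2$ vertices of each intersection in (a). We complete the rows one at a time. Let $Z$ be the set of arcs used by earlier rows and $Y=R\sm Z$. We stop if $|Z(\pi)\cap U_w|>\sqrt u\,n_w$ for some $\pi$ and $w$. Row $w$ is built in four phases.

\emph{Phase 1.} Lay out in a line $\alpha n_w$ \emph{blocks} of $2k-2$ empty positions, followed by the segments, with a further $k-1$ empty positions after each block and each segment. Fill the blocks first, from left to right, and then the other empty positions. Each vertex is chosen uniformly among the unused vertices of $U_w\sm U_w^0$ that make all newly full windows arcs of $Y$. These windows define at most $k$ patterns, with distinct supports, so by (a) there are at least $\sigma n_w/4$ choices.

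Say that a block $y_1\dots y_{2k-2}$ \emph{accepts} $x\in U_w$ if $y_1\dots y_{k-1}\,x\,y_k\dots y_{2k-2}$ is a path in $Y$. When we choose $y_i$, this asks that $y_i\ne x$ and imposes at most one pattern, whose support contains $x$, beyond the at most one already present. Thus at least $\sigma n_w/4$ of the at most $n_w$ choices are suitable. So each block accepts $x$ with conditional probability at least $(\sigma/4)^{2k-2}$, and whp every $x\in U_w$ is accepted by at least $4\delta n_w$ blocks. We stop if this fails.

\emph{Phase 2.} Let $U'$ denote the current set of unused vertices of $U_w\sm U^0_w$. While $|U'|>\delta n_w$ we extend the sequence by one vertex. We maintain that its final state $t$ has $|R(t,*)\cap U'|\ge\sigma\delta n_w/2$, which holds initially by (a). Let $t^-$ consist of the last $k-2$ vertices of $t$, and for $x$ not in $t^-$ let $g(x)=|R(t^-,x,*)\cap U'|$. Applying typicality to the patterns $(t^-,*,y)$ with $y\in U'$, singly and in pairs, gives
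\[ \sum_x\big(g(x)-\rho'|U'|\big)^2\le4\xi n^3. \]
Hence at most $\sigma\delta n_w/10$ vertices $x$ have $g(x)<\rho'|U'|/2$. We append a uniformly random vertex of $Y(t,*)\cap U'$ other than these. There are at least $\sigma\delta n_w/4$ choices, and the invariant is preserved.

\emph{Phase 3.} Close the sequence into a cycle with $k-1$ vertices of $U^0_w$, chosen as in Phase 1. There are at least $\sigma\delta n_w/5$ choices for each.

\emph{Phase 4.} At most $3\delta n_w$ vertices of $U_w$ remain. Insert each in turn in the middle of a uniformly random block that accepts it and has had no insertion. There are at least $\delta n_w$ choices.

It remains to show that whp we do not stop because of $Z$. Let $K=(5/(\sigma\delta))^k$ and fix an arc $e$. The number of positions in each phase is determined in advance, and every random choice has at least $\sigma\delta n_w/5$ options. There are at most $2n_w$ possible locations for a window that avoids the segments, counting those through the middle of a block. So, given the earlier rows, $e$ occurs as such a window with probability at most $2Kn_w^{1-k}$, and only if its vertices lie in $U_w$.

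Any other window that does not lie within a segment meets exactly one segment, in an initial or final part of some length $j<k$, and this part is an interval of the window. Given the segment and the interval of $e$, there are at most two locations, and $e$ occurs at each with probability at most $K(un/2)^{j-k}$. By (b) and (c), the sum over all rows of the conditional probability of using $e$ is therefore at most
\[ 2K4^ku+2k^2K(2/u)^k\eta\le\sqrt u/2. \]
A row uses at most one arc completing any given pattern. By Lemma~\ref{dom}, whp $|Z(\pi)\cap U_w|\le\sqrt u\,n_w$ throughout, for all $\pi$ and $w$.
\end{proof}

\subsection{Wires}

It is essential that the routing system is larger than $X$ by only a constant factor. We achieve this by working in a Hamming graph of bounded dimension.

\begin{lemma}\label{route}
There is a routing system for $X$ in which each route has at most $8k$ steps and each state is visited $O(pn)$ times in total.
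\end{lemma}

\begin{proof}
Let $\Omega$ be the set of states, $r=4k$ and $q=\lceil|\Omega|^{1/r}\rceil$. Then $q\le n^{1/4}$ and $q^r\le2|\Omega|$. Identify $\Omega$ with a subset of $[q]^r$, and fix a map $[q]^r\to\Omega$ that is the identity on $\Omega$ and has fibres of size at most $2$. It suffices to find the routes in $[q]^r$, as we can then apply this map. Let $\Gamma$ be the graph on $[q]^r$ joining points that differ in exactly one coordinate.

For each $e\in X$ independently choose a uniformly random point of $[q]^r$. Let $Q_e$ go from the head of $e$ to this point and then to the tail of $e$, in each half correcting the coordinates in the order $1,\dots,r$. Each state is the head or tail of at most $D:=3pn$ arcs of $X$ in either role. Consider an oriented edge of $\Gamma$ that changes coordinate $j$. It can occur in the first half of $Q_e$ for only $q^{j-1}$ heads, and then does so with probability $q^{-j}$. It can occur in the second half for only $q^{r-j}$ tails, and then does so with probability $q^{j-r-1}$. So each edge of $\Gamma$ is traversed at most $4D/q$ times in expectation. By Lemma~\ref{dom} we can assume that each is traversed at most $M:=8D/q$ times. Then each point is visited $O(qM)=O(pn)$ times.

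Let $\Gamma_j$ consist of the edges of $\Gamma$ that change a coordinate greater than $j$, and let $M_j=M+jq$. Let $\pi_{ji}$ be the map that sets coordinate $j$ to $i$. For each $j\in[r]$, $i\in[q]$ and oriented edge $(a,b)$ of $\Gamma_{j-1}$, we include $\lceil M_r/q\rceil$ copies of the closed route
\begin{equation}\label{square}
a,\ b,\ \pi_{ji}b,\ \pi_{ji}a,\ a.
\end{equation}
Each point occurs in \eqref{square} for $O(q^2)$ choices of $(j,i,a,b)$. So these routes visit it $O(qM+q^2)=O(pn)$ times.

Now let $L\sub X$ be balanced. The sum $f_0$ of the chains of the $Q_e$ with $e\in L$ is a circulation on $\Gamma_0=\Gamma$ with $|f_0|\le M_0$. Suppose we have an integer circulation $f_{j-1}$ on $\Gamma_{j-1}$ with $|f_{j-1}|\le M_{j-1}$. By Lemma~\ref{flow}(i), it is a sum of integer circulations $g_1,\dots,g_q$ with $|g_i|\le\lceil M_{j-1}/q\rceil$. Let $f_j$ be the sum over $i$ of the image of $g_i$ under $\pi_{ji}$. This is a circulation on $\Gamma_j$. An edge of $\Gamma_j$ receives contributions from only one $i$ and from $q$ preimages, so $|f_j|\le M_j$.

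The chain of \eqref{square} is
\[ [a,b]-[\pi_{ji}a,\pi_{ji}b]+[b,\pi_{ji}b]-[a,\pi_{ji}a]. \]
Sum this with coefficients $-g_i(a,b)$ over the oriented edges for which the coefficient is positive. The last two terms cancel in the sum, because $g_i$ is a circulation. Summing also over $i$, we obtain $f_j-f_{j-1}$ as the total chain of some of the routes included for this $j$. Finally $f_r=0$, as $\Gamma_r$ has no edges. Thus some of the closed routes have total chain $-f_0$, as required.
\end{proof}

The degrees in the network, and hence the sizes $|H_\nu|$, are bounded in terms of $k$ alone. The same is therefore true of the size of every gadget in the algorithm, and this determines $s$.

\begin{lemma}\label{wires}
WIRES can be carried out with $\Delta(B)=O(pn)$. For every balanced $L\sub X$ there is a partition of $B\cup L$ into balanced sets $H'_\nu\sub H_\nu$.
\end{lemma}

\begin{proof}
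The windows of $(t,z,t')$ have as their sets of variables the non-empty initial and final parts of $z$, so this is a gadget. The constants in a window form a final part of $t$ or an initial part of $t'$. By Lemma~\ref{route} each state is an end of $O(pn)$ wires, so these gadgets are $O(p)$-bounded. Lemma~\ref{embed} gives the first statement.

For the second, start by giving both wires of each network edge to the same end of that edge. Define the chain of a node as the sum of $[t,t']$ over the wires it holds, where the wire goes from $t$ to $t'$. Initially all these chains are zero. Passing one wire of an edge labelled $\{t,t'\}$ to the other end adds $[t,t']$ to one end and subtracts it from the other, and we can choose which end gains by choosing the wire.

Select routes for $L$ as in the definition of a routing system. For each step $(t,t')$ with $t\ne t'$ of a selected route, use the edge joining the step to its route to add $[t,t']$ to the route and subtract it from the step. For any pair $\{t,t'\}$, the steps between $t$ and $t'$ now have chains in $\{0,\pm[t,t']\}$, with sum zero. By Lemma~\ref{flow}(ii) we can reduce all these chains to zero, using each edge among these steps at most once.

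Now each selected route has its own chain, and every other node has chain zero. Give each $e\in L$ to the node $Q_e$, and let $H'_\nu$ be the set of arcs held by $\nu$. A wire from $t$ to $t'$ affects the balance only at $t$ and $t'$, as would a single arc from $t$ to $t'$. Each selected route is closed, or is closed up by its arc $e$. Hence each $H'_\nu$ is balanced.
\end{proof}

\subsection{Junctions and tokens}

\begin{lemma}
JUNCTIONS, TOKENS and FILL can be carried out.
\end{lemma}

\begin{proof}
\emph{Junctions.} Every window of an exit contains a variable from its own interior, so the windows have distinct sets of variables. The constants of a window form a final part of the tail of an arc in $X\cup B$, and each such arc lies in at most two sets $H_\nu$. As $\Delta(X\cup B)=O(pn)$, the gadgets are $O(p)$-bounded. By Lemma~\ref{embed} we can embed them so that the arcs of the exits also have $\Delta=O(pn)$.

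It follows that there are $O(pn^k)$ cells, and that each vertex is fixed or optional in $O(pn^{k-1})$ of them. We assign the cells to rows greedily. For any cell, $O(pn^{k-1})\le N_0/4$ rows are excluded by their claims. At most $N_0/2$ rows already have $Cpn/\gamma$ cells, for a suitable $C=O(1)$. So some row is available.

\emph{Tokens.} We first check that $a_x\ge0$. With each exit having $x$ in its interior, associate the cell $(\nu,e)$ for which that exit was created. With each arc $e\in X\cup B$ having last vertex $x$, associate one cell $(\nu,e)$. These cells are distinct, as the interiors of the exits of $\nu$ avoid the vertices of $H_\nu$. The vertex $x$ is optional in all of them, so they lie in distinct rows of $F_x$. By \eqref{Xdeg}, at least $m$ arcs of $X$ have last vertex $x$. Thus $b_x\le|F_x|$.

We can therefore apply Lemma~\ref{template} with $\tau=O(pn^{k-1})$. The sets $F'_x$ can be chosen greedily, just as the rows for the cells were. Each row then claims $O(pn/\gamma)$ vertices. It receives at most $40$ token cells for each of these, so it claims $O(pn/\gamma)$ vertices throughout.

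Next we check that the sequences of a token form a gadget. The windows containing $x$ have $k-1$ variables, and their sets of variables differ from one another. All other windows have $k$ variables, and within a single sequence these sets differ too. Consider windows not containing $x$ from sequences $i$ and $i'$, with the same variables. If they meet $t$ or $t'$, then their $y$-variables have indices $\pm\{i,2i,\dots,ci\}=\pm\{i',2i',\dots,ci'\}$ for some $1\le c<k$, so $i=i'$. Otherwise their indices form a $k$-term progression in $\mathbb Z_{q_0}$ with difference $i$, and also one with difference $i'$. Then $i'\equiv ci$ and $i\equiv c'i'$ for some $|c|,|c'|<k$. As $i,i'\le40$ and $q_0>100k$, these are equalities of integers, so again $i=i'$.

Since $|T_x|=O(pn^{k-1})$, these gadgets are $O(p)$-bounded. Each must avoid $O(pn/\gamma)$ vertices. So Lemma~\ref{embed} embeds them, and their arcs have $\Delta=O(pn)$.

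\emph{Filling.} We apply Lemma~\ref{close} to $R=G_4$, with $\sigma=(\rho/6)^k/2$ and with $\sqrt p,\gamma$ in place of $\eta,u$. Each row has $O(pn/\gamma)$ segments and $|U_w|=n-O(pn/\gamma)$. So (a) holds by typicality, and (c) holds as $N_0(n/2)^{1-k}\le4^k\gamma$. For (b), we can match each cell with a different exit or token path having the same starting and ending states. The first and last arcs of these paths are distinct for different cells, and form a $k$-digraph with $\Delta=O(pn)$. Hence a $j$-tuple is an initial or final part of $O(pn^{k-j})$ segments.
\end{proof}

If we replace a segment from FILL by any walk with the same starting and ending states, then the windows not lying within it are unchanged. So any such way of filling the cells turns the rows of $W_0$ into closed walks.

\begin{lemma}\label{Areg}
$A$ is balanced and regular of degree $N_0-m$.
\end{lemma}

\begin{proof}
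Fill each cell $(\nu,e)$ with the exit created for it, and share the paths of each token arbitrarily among its cells. The two wires of each network edge also form a closed walk. Together with the rows of $W_0$, these closed walks use each arc of $A$ once, so $A$ is balanced.

A vertex $x$ occurs exactly once in each row outside $F_x\cup F'_x$, either in $U_w$ or as a fixed vertex of a cell. Its other occurrences are on wires, in interiors of exits, and once for each token in $T_x$. As $|T_x|=a_x+|F'_x|$, its degree is
\[ (N_0-|F_x|-|F'_x|)+(b_x-m)+(a_x+|F'_x|)=N_0-m.\qedhere \]
\end{proof}

\section{Approximate decomposition}

Here we construct the rows of $W_1$. In this section implicit constants may depend on all parameters except $n$.

By Lemma~\ref{Areg}, $G\sm A$ is balanced and regular. The $k$-digraph $G'$ is obtained from it by removing $X$, and contains $G_5$. Thus
\begin{itemize}[topsep=2pt,itemsep=0pt]
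\item $|G'(\pi)|\ge\rho n/7$ for every pattern $\pi$;
\item the numbers of arcs of $G'$ entering and leaving any state differ by at most $8\xi n$;
\item each vertex occupies each position in $|G'|/n\pm10\xi n^{k-1}$ arcs of $G'$.
\end{itemize}
Also $|G'|/n=N-N_0-(2u\pm6\xi)n^{k-1}$ by \eqref{Xdeg}. As $N\le n^{k-1}$ and $u\ll\gamma$, this gives $N_1\le n^{k-1}$. Since $N_1=|G'|/n+uN_1\pm1$, we deduce
\begin{equation}\label{N2}
un^{k-1}/2\le N_2\le3un^{k-1}.
\end{equation}

\subsection{Hypergraph matching}

\begin{lemma}\label{bulk}
For $w\in W_1$ there are sets $U_w$, and families $\mathcal P_w$ of vertex-disjoint $h$-vertex paths of $G'$ avoiding $U_w$, such that no arc lies on two of the paths and the following hold.
\begin{enumerate}
\item Each $|U_w|\ge un/2$, and (a) and (c) of Lemma~\ref{close} hold with $R=X_1$ and $\sigma=p^k/2$.
\item The set $Z$ of arcs of $G'$ on none of the paths has $\Delta(Z)\le\eta n$.
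\item Say that $w$ \emph{misses} $x$ if $x$ lies neither in $U_w$ nor on a path of $\mathcal P_w$. Each row misses at most $\eta n$ vertices, and each vertex is missed by at most $\eta n^{k-1}$ rows.
\item At most $\eta n$ of the paths start or end at any given state.
\end{enumerate}
\end{lemma}

\begin{proof}
Put each vertex in each $U_w$ independently with probability $u$. By Chernoff bounds, whp each $|U_w|=(1+o(1))un$, condition (a) holds, and each $k$-set lies in at most $2u^kn^{k-1}$ of the $U_w$. This gives (i).

Consider the random walk on $h$ vertices that starts with a uniformly random arc of $G'$ and repeatedly follows a uniformly random arc of $G'$ leaving its current state. Let $\lambda(P)$ be the probability that it equals $P$. Then $\lambda(P)=O(n^{-h})$ for every $P$. As $G'$ is nearly balanced and $\xi\ll h^{-1}$, induction on $i$ shows that the $i$th arc equals a given arc of $G'$ with probability $(1\pm\xi^{2/3})/|G'|$. Consequently the $i$th vertex equals a given vertex with probability $(1\pm\sqrt\xi)/n$. By the bound on $\lambda$, these probabilities change by a factor $1-O(1/n)$ if we also require the walk to be a path.

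Let $\mathcal H$ be the hypergraph whose vertices are the arcs of $G'$ and the pairs $(w,x)$ with $w\in W_1$ and $x\notin U_w$. For each $w$ and each $h$-vertex path $P$ of $G'$ avoiding $U_w$, it has an edge consisting of the arcs of $P$ and the pairs $(w,x)$ with $x$ on $P$. We give this edge the weight
\[ \omega(w,P)=\frac{(1-\eta/4)\,n\,\lambda(P)}{h(1-u)^{h-1}}. \]

Whp every $h$-vertex path avoids $(1+o(1))(1-u)^hN_1$ of the sets $U_w$. As $(1-u)nN_1=(1+o(1))|G'|$ and $h^{-1}\ll\eta$, each arc then has weighted degree $(1-\eta/4)(1\pm\eta/8)$. Conditional on $x\notin U_w$, the weighted degree of $(w,x)$ has expectation $(1-\eta/4)(1\pm2\sqrt\xi)$. It changes by $O(1/n)$ when any other vertex is added to or removed from $U_w$, so it is concentrated by McDiarmid's inequality. We fix the $U_w$ so that all these estimates hold. Then all weighted degrees lie in $[1-\eta/2,1]$.

Each weight is $O(n^{1-h})$. Two arcs of one path involve at least $k+1$ vertices, so they lie in $O(n^{k-1}\cdot n^{h-k-1})$ edges. A pair $(w,x)$ and any other vertex of $\mathcal H$ determine the row and at least two vertices of the path, so they lie in $O(n^{h-2})$ edges. Hence all weighted codegrees are $O(1/n)$.

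We apply Lemma~\ref{nibble} with $r=2h$ and two kinds of functions. The first kind counts the vertices of an edge lying in a set $S$. Here $S$ is the set of arcs completing a given pattern, or of pairs with a given row, or of pairs with a given vertex. Each such $S$ has size $\Omega(n)$, so the matching covers all but at most $\eta|S|$ of its elements. This gives (ii) and (iii). The second kind indicates whether $P$ starts or ends at a given state. The total weight of such edges is $\Omega(n)$ and at most $5n/h$, which gives (iv). We let $\mathcal P_w$ consist of the paths $P$ for which $(w,P)$ is in the matching.
\end{proof}

\subsection{Completing the rows}

In step (ii) of APPROXIMATE DECOMPOSITION, each row has at most $n/h+\eta n\le2\eta n$ segments. By Lemma~\ref{bulk}(iii) and (iv), each $j$-tuple with $1\le j<k$ is an initial or final part of at most $3\eta n^{k-j}$ segments. So Lemma~\ref{close} applies to $R=X_1$, with $3\eta$ in place of $\eta$. The rows of $W_1$ thus become arc-disjoint Hamilton cycles in $G'\cup X_1$ that cover $G'\sm Z$.

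\section{Exact decomposition}

We now finish the proof of Theorem~\ref{main}, and then deduce Theorems~\ref{complete} and~\ref{dudeney}.

\subsection{Leftover arcs}

In COVER we distribute the arcs of $Z$ greedily. By Lemma~\ref{bulk}(ii), each of them shares a vertex with at most $k^2\eta n^{k-1}$ others. Also $|Z|\le\eta n^k$, so at most $2\sqrt\eta n^{k-1}$ rows are full at any time. By \eqref{N2}, a suitable row is always available.

We apply Lemma~\ref{close} to $R=X_2$, with $\sigma=p^k/2$ and $\sqrt\eta$ in place of $\eta$. Condition (a) holds by typicality, as $|U_w|\ge(1-k\sqrt\eta)n$. Condition (b) holds as $\Delta(Z)\le\eta n$, and (c) holds by \eqref{N2}.

We now have $N-N_0$ arc-disjoint Hamilton cycles in $G\sm A$ that cover $G'$. The set $L$ of remaining arcs of $G\sm A$ lies in $X$. By Lemma~\ref{Areg} it is balanced and regular of degree $N-(N_0-m)-(N-N_0)=m$.

\subsection{Rerouting}

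The next lemma completes the proof of Theorem~\ref{main}.

\begin{lemma}\label{absorb}
If $L\sub X$ is balanced and regular of degree $m$, then the cells can be filled so that the rows of $W_0$ are Hamilton cycles decomposing $A\cup L$.
\end{lemma}

\begin{proof}
Take the sets $H'_\nu$ from Lemma~\ref{wires}. Say that the cell $(\nu,e)$ \emph{waits} at the head of $e$ if $e\in H'_\nu$, and at the tail of $e$ otherwise. Since $H'_\nu$ is balanced, the number of cells of $\nu$ waiting at a state $t$ equals the number of arcs of $H_\nu$ with tail $t$. This is also the number of exits of $\nu$ starting at $t$. So we can match the cells of $\nu$ to its exits, with each cell receiving an exit that starts where it waits.

Fill $(\nu,e)$ with this exit, preceded by the arc $e$ if $e\in H'_\nu$. The result is a path from $\tail(e)$ to $\mu_\nu$, and its vertices outside these two states are optional in the cell. Altogether we have used each exit and each arc of $B\cup L$ exactly once.

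Fix a vertex $x$. It now occurs as an optional vertex once for each exit with $x$ in its interior, and once for each arc of $B\cup L$ with last vertex $x$. As $L$ has degree $m$, there are exactly $b_x$ such occurrences, and they lie in distinct rows of $F_x$. So the set $F^*$ of rows in $F_x$ that lack $x$ has size $a_x$. By Lemma~\ref{template} there is a perfect matching from $T_x$ to $F^*\cup F'_x$. For each token in $T_x$, put its path containing $x$ in the cell of its matched row, and put its other paths in its other cells.

After doing this for every $x$, each arc of $A\cup L$ is used exactly once. Each row in $F_x\cup F'_x$ contains $x$ exactly once. So does every other row of $W_0$, where $x$ either lies in $U_w$ or is fixed in exactly one cell. Hence all the rows are Hamilton cycles.
\end{proof}

\subsection{Orientations}

It remains to choose orientations to which Theorem~\ref{main} applies.

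\begin{proof}[Proof of Theorem~\ref{dudeney}]
Give each $3$-set of vertices one of its two cyclic orders, independently at random. Let $G$ consist of the triples $(x,y,z)$ that agree with the chosen order. Then $G$ is a union of arc-disjoint closed walks of length $3$, so it is balanced, and it is regular of degree $\binom{n-1}2$. By Chernoff bounds, whp it is $(\xi,s)$-typical with density $1/2$, for any fixed $\xi$ and $s$. For each path $xyz$ of $K_n$, exactly one of $(x,y,z)$ and $(z,y,x)$ lies in $G$. So the Hamilton decomposition given by Theorem~\ref{main} has the required property.
\end{proof}

For Theorem~\ref{complete} we use three known results. A \emph{tight Euler tour} of a $k$-graph is a cyclic sequence of vertices whose windows, regarded as sets, list every edge exactly once. Its windows form a balanced $k$-digraph. The \emph{minimum codegree} is the least number of edges containing a $(k-1)$-set. For each $k\ge2$ there is $c>0$ such that, for large $n$, every $k$-graph on $n$ vertices with minimum codegree at least $(1-c)n$
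\begin{itemize}[topsep=2pt,itemsep=0pt]
\item has a tight Hamilton cycle (Katona and Kierstead~\cite{KK});
\item has a tight Euler tour, if all its vertex degrees are divisible by $k$ (a special case of the main theorem of~\cite{GJKO}).
\end{itemize}
The third result is the existence of designs, due to Keevash~\cite{Ke} (see also~\cite{GKLO}): for fixed $q>k$, if $n'$ is large and $\binom{q-i}{k-i}\mid\binom{n'-i}{k-i}$ for $0\le i<k$, then $K^k_{n'}$ can be decomposed into copies of $K^k_q$.

\begin{proof}[Proof of Theorem~\ref{complete}]
Fix a large $q\equiv1\pmod{k!}$. Then $k\mid\binom{q-1}{k-1}$, so $K^k_q$ has a tight Euler tour. Take $n\le n'\le n+O(1)$ with $n'\equiv q$ modulo $k!\prod_{i<k}\binom{q-i}{k-i}$. Decompose $K^k_{n'}$ into copies of $K^k_q$, which we call \emph{blocks}, and let $V$ be a set of $n$ of its vertices. Independently select each block inside $V$ with probability $\theta=c/4$. On each selected block place an independent uniformly random relabelling of the Euler tour. Let $G^*$ be the balanced $k$-digraph formed by the windows of these tours.

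Consider $j\le s$ patterns with distinct supports $S_1,\dots,S_j$. For all but $O(1)$ vertices $x$, the sets $S_i\cup\{x\}$ lie in distinct blocks inside $V$. Indeed, only $O(1)$ blocks contain two of the supports, or contain a support and a vertex outside $V$. Each such $x$ completes all the patterns in $G^*$ with probability $(\theta/k!)^j$. The number of $x$ that do so depends on $O(n)$ blocks, each with effect $O(1)$. By McDiarmid's inequality, whp $G^*$ is $(\xi,s)$-typical with density $\theta/k!$, for any fixed $\xi$. Similarly, whp the $k$-graph $H$ of edges of $K^k_n$ in no selected block has minimum codegree at least $(1-3\theta)n$. We fix such an outcome.

Let $R=\frac dn\binom nk$, and let $r\in\{0,\dots,d-1\}$ satisfy $r\equiv R\pmod d$. Since $kR/d=\binom{n-1}{k-1}$ is an integer, $d\mid kr$. So $r$ is a multiple of the order of the subgroup of $\mathbb Z_d$ generated by $k$, and there is a set $I\sub\mathbb Z_d$ of size $r$ with $I+k=I$. Take a tight Hamilton cycle of $H$, with positions indexed by $\mathbb Z_n$. Let $J$ consist of its edges whose first position lies in $I$ modulo $d$. Then $J$ is a union of $r$ edge-disjoint Hamilton $(k-d)$-cycles. The degrees in $J$ at positions $i$ and $i-1$ differ by $1_{i\in I}-1_{i-k\in I}=0$, so $J$ is regular of degree kr/d.

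It follows that $K^k_n\sm J$ is regular of degree $k(R-r)/d$, which is a multiple of $k$. Each block also has degrees divisible by $k$, and hence so does $H\sm J$. As $H\sm J$ has minimum codegree at least $(1-c)n$, it has a tight Euler tour. Adding the windows of this tour to $G^*$ gives a balanced $k$-digraph $G$ containing exactly one ordering of each edge of $K^k_n\sm J$. It is regular of degree $(R-r)/d$.

By Theorem~\ref{main}, $G$ has a Hamilton decomposition, so $K_n^k\sm J$ decomposes into tight Hamilton cycles. Each of these splits into $d$ Hamilton $(k-d)$-cycles, according to the first positions of its edges modulo $d$. Together with the $r$ cycles forming $J$, these decompose $K^k_n$.
\end{proof}

\section{Concluding remarks}

Our results require $n$ to be large in terms of $k$. They leave open the Bailey--Stevens and wreath conjectures when $k$ is comparable with $n$, and finitely many odd cases of Dudeney's problem. It would be interesting to know whether junctions and tokens can also give decompositions into prescribed tight cycle factors, as in the hypergraph Oberwolfach problem discussed in~\cite{GKO}, or exact versions of the minimum codegree results of~\cite{JKS}.

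\end{document}
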